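\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{a4wide,amssymb,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\M}{\mathrm M}

\title{Murphy's law for instanton moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a closed oriented four-manifold with $b_1=0$ and $b^+=1$, for instance the complex projective plane or any rational surface. We construct a single smooth metric on $X$ whose moduli spaces of $SU(2)$-instantons exhibit all finite homotopy types. More precisely, for every finite connected complex and every sufficiently large charge, the boundary of a thickening of the complex occurs infinitely many times as a transversally cut out component of the moduli space. In particular, every finitely presented group is the fundamental group of a component. The metric can be taken equal to any given metric outside an arbitrarily small ball. The proof shows that the quadratic term of the obstruction to gluing instantons can be prescribed at will along a surface on which the self-dual harmonic form vanishes to high order.
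\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

On a projective surface with a Hodge metric, irreducible anti-self-dual connections correspond to stable vector bundles \cite{D85}. In the same way, framed instantons on $\R^4$ correspond to framed bundles on $\mathbb P^2$ \cite{D84}. The moduli spaces of framed sheaves on projective stacks constructed by Bruzzo and Sala \cite{BS}, combined with the work of Eyssidieux and Sala \cite{ES}, extend this description to open K\"ahler surfaces with a suitable stacky compactification. All these algebraic moduli spaces are quasi-projective, so that their topology is of finite type. They also become simpler as the charge grows: by theorems of Gieseker and Li \cite{GL} and O'Grady \cite{OG}, the moduli space of stable bundles on a polarized surface is irreducible when $c_2$ is large.

The instanton equation makes sense for every metric, and one would like to know how much of this picture depends on the presence of a complex structure. Let $(X,g)$ be a closed oriented Riemannian four-manifold. Denote by $\mathrm B_k(X)$ the space of gauge equivalence classes of irreducible $SU(2)$-connections with $c_2=k$, and by $\M_k(X,g)\subset\mathrm B_k(X)$ the moduli space of anti-self-dual ones. Atiyah and Jones \cite{AJ} conjectured, for framed connections on the round sphere, that this inclusion is an equivalence in a range of degrees which tends to infinity with $k$. Their conjecture was proved by Boyer, Hurtubise, Mann and Milgram \cite{BHMM}. The same question is asked for all four-manifolds (see the introduction of \cite{G}). It was answered positively for ruled surfaces by Hurtubise and Milgram \cite{HM} and for rational surfaces by Gasparim \cite{G}, in both cases by means of holomorphic bundles. For an arbitrary metric, Taubes proved that $\M_k(X,g)$ is nonempty for large $k$ \cite{T84}, and that the expected topology appears in a suitable direct limit over $k$ \cite{T89}.

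In this paper we show that, before passing to the limit, the low-degree topology of these moduli spaces obeys no law at all, even on the projective plane and for one fixed metric. This is a gauge-theoretic counterpart of the universality theorem of Mn\"ev \cite{Mn} and of Vakil's ``Murphy's law'' \cite{V}.

We now state the results. A connected component of $\M_k(X,g)$ is called \emph{regular} if $d_A^+$ is surjective at all its points. If $b_1(X)=0$ and $b^+(X)=1$, a regular component is a manifold of dimension $8k-6$. By a \emph{domain} we mean a compact connected $n$-dimensional submanifold with boundary $N\subset\R^n$, with $n\ge0$. We put
\[
\Sigma_k(N):=\partial\bigl(N\times D^{8k-5-n}\bigr),
\]
with the corners rounded.

\begin{theorem}\label{thm:main}
Let $X$ be a closed connected oriented four-manifold with $b_1(X)=0$ and $b^+(X)=1$. Let $g_0$ be a metric on $X$ and $U\subset X$ a nonempty open set. There exists a $C^\infty$ metric $g$, equal to $g_0$ outside $U$, with the following property. For every domain $N$ and every $k\ge k_0(N)$, the moduli space $\M_k(X,g)$ has infinitely many regular components which are diffeomorphic to $\Sigma_k(N)$ and null-homotopic in $\mathrm B_k(X)$.

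The integer $k_0(N)$ depends only on $N$, and is equal to $1$ when $N$ is a point.
\end{theorem}

Every finite connected complex is homotopy equivalent to a domain, and the map $\Sigma_k(N)\to N$ is $(8k-6-n)$-connected. This gives the following.

\begin{corollary}
Let $g$ be as in Theorem \ref{thm:main}. For every finite connected complex $L$, every integer $q$ and all sufficiently large $k$, infinitely many compact components of $\M_k(X,g)$ admit a $q$-connected map to $L$. In particular:
\begin{itemize}
\item every finitely presented group is the fundamental group of a component of $\M_k(X,g)$ for all large $k$;
\item for every $i\ge0$ and all large $k$, the kernel of $H_i(\M_k(X,g))\to H_i(\mathrm B_k(X))$ is not finitely generated.
\end{itemize}
\end{corollary}

Thus on a rational surface both the connectedness of the moduli spaces and the Atiyah--Jones property can be destroyed, the latter in every degree, by changing a K\"ahler metric in a small ball. The same holds for framed connections, since the framing bundle is trivial over our components.

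We do not claim that $g$ is generic. However, compact regular components persist under small changes of the metric, and we obtain a statement about open sets of metrics.

\begin{corollary}
Let $X$ be as in Theorem \ref{thm:main}, $N$ a domain, $k\ge k_0(N)$ and $j\ge1$. The metrics for which the moduli space of charge $k$ has at least $j$ regular components diffeomorphic to $\Sigma_k(N)$ form a nonempty open set. It contains real analytic metrics, and metrics which are generic in the sense of Freed and Uhlenbeck \cite{FU}.
\end{corollary}

All these open sets contain $g$, so there is no stable range which is locally uniform among generic metrics. We do not decide whether an individual generic smooth metric has a stable range. Our method needs a self-dual harmonic form, and says nothing about $S^4$.

Let us explain the idea of the proof. Let $\omega$ be the self-dual harmonic form of $X$. A configuration of $k$ instantons of size about $\sqrt t$ looks from a distance like a triple $tM=t(M^1,M^2,M^3)$ of self-dual currents supported at $k$ points. Gluing it to the trivial connection is obstructed by an element of $\mathfrak{su}(2)$, whose leading term $t\langle\omega,M\rangle$ goes back to Taubes \cite{T84} and Donaldson \cite{D86}. The next term has the form $t^2K(M,M)$, where $K$ is a skew form built from the Green operator of $X$.

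Suppose that, in a flat chart, $\omega=\re(z^8dz\wedge dw)$, and place the instantons on the plane $z=0$. The leading term then vanishes. So does the local singular part of $K$, because $\omega$ has large weight under the rotations of the $z$-plane. What is left is a smooth kernel, and we prove that its jets can be prescribed by changing the metric. This allows us to encode an arbitrary polynomial in the obstruction. Moreover, the higher the order to which $K$ already vanishes at a point, the stronger the norm in which the change of metric is small. The construction can therefore be repeated infinitely often, and converges in $C^\infty$.

The analytic framework for gluing is that of \cite{T84} and \cite{DK}, Sect.~7.2; see also \cite{FL}. The idea of choosing a closed form first and a metric afterwards goes back to Calabi \cite{C}. It was applied to self-dual forms by Honda \cite{H}, and a version with rapidly vanishing errors is used by He and Salm \cite{HS}. The second order open mapping argument of Section \ref{sec:control} is modelled on those of geometric control theory (\cite{AS}, Ch.~20).

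This paper is organized as follows. Section \ref{sec:multipoles} introduces the form $K$, and Section \ref{sec:control} shows how to prescribe it. In Section \ref{sec:existence} we construct on $X$ a metric from which the induction can start. In Section \ref{sec:gluing} we compute the gluing obstruction to second order. Section \ref{sec:components} contains the encoding of polynomials and the proof of Theorem \ref{thm:main}. An appendix provides a local deformation of the harmonic form.

\subsection*{Conventions}
The manifold $X$ is always as in Theorem \ref{thm:main}. A \emph{current} is a differential form with distributional coefficients. We write $\langle\ ,\ \rangle$ for the $L^2$ pairing and a dot for the pointwise inner product.

If $h\colon\Lambda^-\to\Lambda^+$ is a bundle map of norm less than $1$, we denote by $g_h$ the metric with the same volume form as $g$ whose anti-self-dual forms are the solutions of $F^++hF^-=0$. A form $\eta$ is self-dual for $g_h$ if and only if $\eta^-=-h^*\eta^+$.

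Let $\Pi$ be the orthogonal projection onto the self-dual harmonic forms. For a self-dual current $m$ we define the $1$-current $Pm$ by
\[
d^+Pm=m-\Pi m,\qquad d^*Pm=0,
\]
and we set $S=d^-P$. By Stokes' theorem $S$ has norm at most $1$ on $L^2$. Since $b_1(X)=0$, a $1$-current killed by $d^+$ is exact. On $\R^4$ the corresponding operators are $P_0m=c_0\,d^*(|x|^{-2}*m)$ and $S_0=d^-P_0$, where $c_0$ is chosen so that $d^+P_0m=m$.

On $\C^2$ we use coordinates $x=(z,w)$, denote by $\varpi$ the K\"ahler form, and put $d^c=i(\bar\partial-\partial)$.

\section{Multipoles and their interaction}\label{sec:multipoles}

In this section we introduce the bilinear form which will govern the gluing obstruction.

\subsection{Adapted pairs}
Set
\[
\Omega:=z^8\,dz\wedge dw,\qquad Z:=\{z=0\}\subset\C^2 .
\]

\begin{definition}
An \emph{adapted pair} $(g,\omega)$ consists of a metric $g$ and a closed self-dual form $\omega$ on $X$, together with an oriented chart onto a ball $B\subset\C^2$ centred at $0$ in which $g$ is Euclidean and $\omega=\re\Omega$.
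\end{definition}

By a \emph{rotation} we always mean a map $(z,w)\mapsto(e^{i\varphi}z,w)$. A current has \emph{weight at most $j$} if it is a sum of currents on which the rotations act by characters $e^{il\varphi}$ with $|l|\le j$. The operator $P_0$ preserves this property. Since $\Omega$ transforms by $e^{9i\varphi}$, for every rotation invariant cutoff function $\beta$ we have
\begin{equation}\label{eq:weight}
\int\beta\,\Omega\wedge\alpha=0\qquad\text{if $\alpha$ has weight at most $8$.}
\end{equation}

\begin{definition}
A \emph{multipole} is a real self-dual current supported on a finite subset of $Z$. Its coefficients are derivatives of Dirac measures, and its \emph{transversal order} is the largest number of derivatives in $z,\bar z$ which occurs. A pair of multipoles is \emph{admissible} if the sum of their transversal orders is at most $6$.
\end{definition}

Constant self-dual forms have weight at most $1$, so a multipole of transversal order $j$ has weight at most $j+1$. If $j\le7$, it annihilates $\xi\omega$ for every smooth function $\xi$.

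\subsection{The interaction form}
Let $(g,\omega)$ be an adapted pair. In this subsection we allow $g$ to be modified on a compact subset of $B\setminus Z$, provided that $\omega$ stays self-dual. Let $\beta$ be a rotation invariant cutoff function supported in $B$, and let $B'$ be an open set on which $\beta=1$ and the metric is Euclidean.

For a self-dual current $m$ with compact support in $B'$ write $Pm=\beta P_0m+b$. By elliptic regularity $b$ is smooth on $X$ and depends continuously on $m$. We define
\[
K_\beta(m,m'):=\int_X\omega\wedge\bigl(Pm\wedge Pm'-\beta\,P_0m\wedge P_0m'\bigr),
\]
by which we mean
\begin{equation}\label{eq:K}
\int_X\omega\wedge\bigl(b\wedge\beta P_0m'+\beta P_0m\wedge b'+b\wedge b'+(\beta^2-\beta)P_0m\wedge P_0m'\bigr).
\end{equation}
This is a skew form which is continuous in each current, hence it has a smooth kernel on $B'\times B'$. By \eqref{eq:weight} its value on an admissible pair does not depend on $\beta$. We denote this value by $K(m,m')$ and call $K$ the \emph{interaction form}. If the two multipoles have disjoint supports, \eqref{eq:weight} also gives
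\begin{equation}\label{eq:disjoint}
K(m,m')=\int_X\omega\wedge Pm\wedge Pm' .
\end{equation}
We shall often use the identity
\begin{equation}\label{eq:gauge}
\int_X\omega\wedge d\xi\wedge a=-\langle\xi\omega,d^+a\rangle .
\end{equation}

A multipole is called \emph{null} if it equals $d^+\alpha$ for a $1$-current $\alpha$ with finite support.

\begin{lemma}\label{lem:null}
{\rm(i)} If $S_0m$ vanishes outside $Z$, the multipole $m$ is null.

{\rm(ii)} If $(m,m')$ is admissible and $m$ is null, then $K(m,m')=0$.
\end{lemma}

\begin{proof}
Identify the currents supported at a point with forms whose coefficients are polynomials in a covector $\zeta$, so that $d$ becomes the Koszul differential $\zeta\wedge$. In (i) the current $dP_0m$ is closed and has finite support. By exactness of the Koszul complex it equals $d\alpha$, with $\alpha$ finitely supported.

For (ii) we may assume that $m=d^+\alpha$ is supported at one point. Let $j$ be its transversal order and $\zeta'$ the component of $\zeta$ conormal to $Z$. Suppose that $\alpha$ has degree $l\ge j$ in $\zeta'$, with top part $\alpha_l$. Then $(\zeta'\wedge\alpha_l)^+=0$. A real decomposable anti-self-dual form is zero, so $\zeta'\wedge\alpha_l=0$, and $\alpha_l=q\zeta'$ for a polynomial $q$. Subtracting $q\zeta$ from $\alpha$ lowers $l$. We may therefore assume that $\alpha$ has transversal order less than $j$, and then $\omega\wedge\alpha=0$.

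Now $Pm=\alpha+d\xi$, with $\xi$ smooth outside the support of $m$. If the supports of $m$ and $m'$ are disjoint, \eqref{eq:disjoint} and \eqref{eq:gauge} give $K(m,m')=0$. The general case follows by continuity, after translating $m'$ along $Z$.
\end{proof}

Let $V$ be the space of multipoles modulo the null ones. It is a direct sum over the points of $Z$, and is filtered by transversal order. For a finite set $T\subset Z$ and an integer $J$, denote by
\[
W(T,J)\subset\Lambda^2V
\]
the span of the admissible pairs of multipoles supported in $T$, each of order at most $J$. Using Lemma \ref{lem:null} and a basis adapted to the filtration, we see that $K$ defines a linear form on $W(T,J)$ whenever $T\subset B$.

\begin{definition}
An adapted pair has \emph{level $J$} if $K$ vanishes on $W(\{0\},J)$.
\end{definition}

\subsection{Rescaling}
Fix a radial function $\beta_0$ which equals $1$ for $|x|\le2$ and vanishes for $|x|\ge3$.

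\begin{definition}
A sequence of adapted pairs $(g_\nu,\omega_\nu)$ is \emph{expanding} if there are numbers $R_\nu\to\infty$ such that the $\nu$-th chart contains the support of $\beta_\nu=\beta_0(\cdot/R_\nu)$, and the kernels of $S-S_0$ and of $K_{\beta_\nu}$ tend to zero in $C^\infty$ on compact subsets of $\C^2\times\C^2$.
\end{definition}

If $(g,\omega)$ is adapted and $\delta>0$, the \emph{rescaled pair} $(\delta^{-2}g,\delta^{-10}\omega)$ is adapted in the coordinates $x/\delta$. The kernels $\mathsf s$ of $S-S_0$ and $\mathsf k$ of $K_\beta$ are replaced by
\begin{equation}\label{eq:scaling}
\delta^4\,\mathsf s(\delta x,\delta x')\qquad\text{and}\qquad\delta^{-6}\,\mathsf k(\delta x,\delta x').
\end{equation}

\begin{lemma}\label{lem:scaling}
Let $(g,\omega)$ have level $J\ge6$. As $\delta\to0$, the rescaled pairs form an expanding sequence, and their interaction forms are $O(\delta^{J-5})$ on each admissible pair.
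\end{lemma}

\begin{proof}
Every monomial in the Taylor series of $\mathsf k$ at $(0,0)$ either has degree at least $7$ in the variables transversal to $Z\times Z$, or has total degree greater than $J$. Both assertions follow from \eqref{eq:scaling}.
\end{proof}

\section{Prescribing the interaction form}\label{sec:control}

Let $\mathcal H$ be the space of smooth bundle maps $h\colon\Lambda^-\to\Lambda^+$ with compact support in $\C^2\setminus Z$ whose image is pointwise orthogonal to $\re\Omega$. If $(g,\omega)$ is adapted and $h\in\mathcal H$ is small and supported in the chart, then $\omega$ is self-dual for $g_h$. In this section we prove the following result.

\begin{theorem}\label{thm:control}
Let $(g_\nu,\omega_\nu)$ be an expanding sequence, with interaction forms $K_\nu$. Let $W\subset\Lambda^2V$ be spanned by finitely many admissible pairs, and let $\varepsilon_\nu\to0$ be positive numbers such that $K_\nu|_W=o(\varepsilon_\nu^2)$. There is a finite-dimensional subspace $H\subset\mathcal H$ with the following property. For infinitely many $\nu$ there is a smooth map $\kappa\mapsto h(\kappa)\in H$, defined near $0\in W^*$ and of size $O(\varepsilon_\nu)$, such that the interaction form of $(g_\nu)_{h(\kappa)}$ equals $\kappa$ on $W$.
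\end{theorem}

We shall not need any information on the first variation of $K$. The theorem will follow from a computation of the second variation.

\subsection{A perturbation formula}
Let $m$ be a multipole of transversal order at most $6$, and let $a$ be its image under the Green operator of $g_h$. Then $d^+a=m+s$, where $s=-h\,d^-a$ is smooth and pointwise orthogonal to $\omega$. Hence $a=P(m+s)+d\xi$ with $\xi$ smooth, and
\begin{equation}\label{eq:s}
s=-(1+hS)^{-1}hSm .
\end{equation}
The terms containing $d\xi$ do not contribute to the interaction form $K^h$ of $g_h$, by \eqref{eq:gauge}. For an admissible pair we thus have
\begin{equation}\label{eq:perturbation}
K^h(m,m')-K(m,m')=L(s,m')+L(m,s')+L(s,s'),
\end{equation}
where $L(m,s):=\int\omega\wedge Pm\wedge Ps$. This is defined as soon as one of the two arguments is smooth.

Along an expanding sequence, $L$ converges to
\[
L_0(m,s):=\lim_{\nu\to\infty}\int\beta_\nu\,\re\Omega\wedge P_0m\wedge P_0s .
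\]
To see that this limit exists, expand $P_0m$ and $P_0s$ at infinity. The $j$-th term of each expansion is the image under $P_0$ of a multipole of order $j$ at the origin. It is $O(|x|^{-3-j})$ and has weight at most $j+1$. The products with $j+j'\le6$ do not contribute outside a large ball, by \eqref{eq:weight}, and the rest of the integrand is $O(|x|^{-5})$. The convergence is uniform when the smooth arguments are bounded in $L^2$ and supported in a fixed compact subset of $\C^2\setminus Z$.

\subsection{Potentials}

\begin{lemma}\label{lem:potential}
Let $m$ be a multipole of transversal order at most $6$, or a form $v\varpi$ with $v\in C_c^\infty(\C^2)$. There is a real function $\chi_m$ on $\C^2\setminus Z$ such that $dP_0m=dd^c\chi_m$ there, and
\[
L_0(m,s)=\int\chi_m\,\im\Omega\wedge s
\]
for all smooth self-dual forms $s$ with compact support in $\C^2\setminus Z$ which are pointwise orthogonal to $\re\Omega$. In the first case $\chi_m$ is harmonic. In the second case it is a fixed nonzero multiple of $|x|^{-2}*v$.
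\end{lemma}

\begin{proof}
Put $G=|x|^{-2}$. If $m$ is the product of $\delta_0$ with $dz\wedge dw$, $\varpi$ or $d\bar z\wedge d\bar w$, a direct computation shows that $(P_0m)^{0,1}=\bar\partial u$ outside $Z$, where $u$ is a constant multiple of
\[
0,\qquad G,\qquad \bar wG/z
\]
respectively. Differentiating and translating, we obtain such a function $u$ for every multipole. After $j\le6$ transversal derivatives, $u\Omega$ is smooth away from the pole and homogeneous of degree $6-j\ge0$. Hence
\[
\Omega\wedge P_0m=d(u\Omega)
\]
as currents on $\C^2$, and this identity can be differentiated along $Z$. For $m=v\varpi$ we have $P_0m=d^c\chi_m$, with $\chi_m$ as in the statement, and the identity holds with $u=i\chi_m$.

For real $m$ we get $P_0m=d\re u+d^c\im u$, and we put $\chi_m=\im u$. It is harmonic wherever $d^+P_0m=0$. Integration by parts gives
\[
\int\beta_\nu\,\Omega\wedge P_0m\wedge P_0s=-\int u\,\Omega\wedge s-\int d\beta_\nu\wedge u\,\Omega\wedge P_0s .
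\]
The last integral tends to zero. Indeed, a term of $u$ with $j$ transversal derivatives has weight at most $j+1$, and its product with $\Omega$ is $O(|x|^{6-j})$. The same is true of the $j$-th term in the expansion of $G*v$ at infinity. For weight reasons only the terms of order at least $7-j$ of $P_0s$ contribute, so the integral is $O(R_\nu^{-1})$. Now take real parts.
\end{proof}

\subsection{The second variation}
The elements of $\mathcal H$ can be written as
\[
h(F)=(e\cdot F)\,\varpi+(e'\cdot F)\,\frac{\im\Omega}{|\im\Omega|^2},
\]
where $e,e'$ are anti-self-dual forms with compact support in $\C^2\setminus Z$. Let $\Phi(e,e')\in W^*$ be the right-hand side of \eqref{eq:perturbation}, computed with $S_0$ and $L_0$ in place of $S$ and $L$.

\begin{lemma}\label{lem:rank}
The quadratic part of $\Phi$ at the origin has the form $\mathcal B(e,e')+\mathcal C(e',e')$, with $\mathcal B$ and $\mathcal C$ bilinear. For every nonzero $c\in W$ the scalar bilinear form $\langle\mathcal B,c\rangle$ has infinite rank.
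\end{lemma}

\begin{proof}
Write $c=\sum c_{ij}\,m_i\wedge m_j$, where $(c_{ij})$ is skew and the $m_i$ have transversal order at most $6$ and are independent in $V$. Put $\chi_i=\chi_{m_i}$ and $F_i=dd^c\chi_i$. By \eqref{eq:s} the quadratic part of $\langle\Phi,c\rangle$ is
\[
\sum c_{ij}\bigl(2L_0(m_i,hS_0hF_j)+L_0(hF_i,hF_j)\bigr).
\]
Let $U_j$ be the potential of $(e\cdot F_j)\varpi$. By Lemma \ref{lem:potential} there is no term quadratic in $e$, because $\im\Omega\wedge\varpi=0$. The mixed term is
\[
2\langle e',\Theta e\rangle,\qquad\text{where}\quad
\Theta e:=\sum_j\bigl(\xi_j\,dd^cU_j-U_j\,dd^c\xi_j\bigr)^-,\quad \xi_j:=\sum_ic_{ij}\chi_i .
\]

Suppose that $\Theta$ has finite rank. Let $e$ tend to $e_0\delta_y$, where $y\notin Z$ and $e_0\in\Lambda^-$. The limit of $\Theta e$ still lies in the image of $\Theta$, so it is smooth at $y$. Away from $y$ it is a nonzero constant multiple of
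\[
\xi\,dd^c(\varrho^{-1})-\varrho^{-1}dd^c\xi,\qquad\text{where}\quad\varrho=|x-y|^2,\quad\xi=\sum_j\bigl(e_0\cdot F_j(y)\bigr)\xi_j .
\]
Assume that $\xi\ne0$, and let $q$ be the first nonzero homogeneous term of its Taylor series at $y$. It is a harmonic polynomial. The homogeneous form $q\,dd^c(\varrho^{-1})-\varrho^{-1}dd^cq$ must be polynomial. Multiplying it by $\varrho^3$, we find that $\varrho$ divides $q\,d\varrho\wedge d^c\varrho$. The polynomial $\varrho$ is irreducible and does not divide $d\varrho\wedge d^c\varrho$, so it divides $q$. This is impossible for a nonzero harmonic polynomial.

Thus $\xi=0$ for all $y$ and $e_0$. Applying $dd^c$ we get $\sum c_{ij}F_i(x)\otimes F_j(y)=0$. The forms $F_i$ are independent by Lemma \ref{lem:null}(i), so that $c=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:control}]
Let $l=\dim W$. By Lemma \ref{lem:rank} and the compactness of the unit sphere of $W$, there are finite-dimensional spaces $E,E'$ of forms such that $\langle\mathcal B,c\rangle$ has rank at least $3l$ on $E\times E'$ for all $c\ne0$. Put $H=E\oplus E'$ and $\Phi_\nu(h)=(K_\nu^h-K_\nu)|_W$. By \eqref{eq:s} and \eqref{eq:perturbation}, $\Phi_\nu\to\Phi$ in $C^\infty$ near $0\in H$.

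Choose subspaces $E_\nu\subset E$ and $E'_\nu\subset E'$ of codimension $l$ on which the differential of $\Phi_\nu$ at $0$ vanishes. Along a subsequence they converge to subspaces $E_\infty$ and $E'_\infty$. On $E_\infty\times E'_\infty$ each form $\langle\mathcal B,c\rangle$ with $c\neq0$ has rank at least $l$. The vectors $e\in E_\infty$ for which $\mathcal B(e,\cdot)\colon E'_\infty\to W^*$ is not surjective therefore form a union of subspaces of codimension at least $l$, parameterized by the projective space of $W$. This is a semialgebraic set of positive codimension. So there are $e\in E_\infty$ and a linear map $\iota\colon W^*\to E'_\infty$ such that $\mathcal B(e,\iota v)=v$.

Approximate $e$ and $\iota$ by $e_\nu\in E_\nu$ and $\iota_\nu\colon W^*\to E'_\nu$. The maps
\[
v\longmapsto\varepsilon_\nu^{-2}\bigl(K_\nu|_W+\Phi_\nu(\varepsilon_\nu e_\nu,\varepsilon_\nu\iota_\nu v)\bigr)
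\]
converge in $C^1$ on the unit ball to $v\mapsto v+\mathcal C(\iota v,\iota v)$. By the inverse function theorem, for large $\nu$ they have a smooth right inverse on a neighbourhood of $0$.
\end{proof}

\section{Existence of adapted pairs}\label{sec:existence}

\begin{theorem}\label{thm:existence}
Let $X$, $g_0$ and $U$ be as in Theorem \ref{thm:main}. For every $J$ there is an adapted pair $(g,\omega)$ of level $J$, with chart contained in $U$, such that $g=g_0$ outside $U$.
\end{theorem}

We use the local model of a multiple fibre of an elliptic surface. Let $C=\C/100\,\mathbb Z[i]$ and
\[
\mathcal N:=\bigl(\{|z|\le1\}\times C\bigr)/\mathbb Z_9,
\]
where the generator acts by $(z,w)\mapsto(e^{2\pi i/9}z,w+100/9)$. The form $\Omega$, the rotations, and the translations in $w$ all descend to $\mathcal N$. We still denote by $Z$ the torus $\{z=0\}$. As a flat oriented disc bundle over a torus, $\mathcal N$ is diffeomorphic to $D^2\times T^2$. We embed it, preserving orientations, in a ball contained in $U$. The proof is divided into three steps.

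\subsubsection*{Step 1: the harmonic form in a wide tube}
Let $g_R$ be metrics on $X$ which equal $g_0$ outside $U$, do not depend on $R$ outside $\{|z|\le1/2\}$, and have the form
\[
\rho_R(|z|)^2|dz|^2+|dw|^2
\]
on $\mathcal N$, with $\rho_R=R$ for $|z|\le1/4$. Let $\omega_R$ be a self-dual harmonic form of $L^2$ norm $1$. Its average over the translations in $w$ is closed and self-dual. It is therefore the sum of a constant multiple of the K\"ahler form and of a form $\re(F_R(z)\,dz\wedge dw)$, with $F_R$ holomorphic. The first summand vanishes because $Z$ is null-homologous. By $\mathbb Z_9$-invariance
\[
F_R(z)=\sum_{j\ge1}c_j(R)\,z^{9j-1},
\]
and these functions are bounded in $L^2$ of the unit disc.

We claim that, after a change of metric in $U\setminus\mathcal N$ which does not depend on $R$, the coefficient $c_1(R)$ stays away from $0$ along some sequence $R\to\infty$. Let $\mu=\chi(|z|)\re\Omega$, where $\chi\ge0$ is a nonzero function supported in $(1/2,3/4)$. Then $\langle\omega_R,\mu\rangle$ is a fixed nonzero multiple of $\re c_1(R)$, and we may assume that it tends to $0$.

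Along a subsequence, $\omega_R$ and $G_R:=S\mu$ converge smoothly on compact subsets of $X\setminus\{|z|\le1/2\}$ to forms $\omega_\infty$ and $G_\infty$. Since $\omega_R$ is exact on $\mathcal N$, Stokes' theorem bounds its $L^2$ norm on $\{|z|\le3/4\}$ in terms of its restriction to the boundary. Hence $\omega_\infty\ne0$. Moreover
\[
\int_{|z|\le7/8}\re\Omega\wedge dP\mu\longrightarrow\langle\re\Omega,\mu\rangle>0 .
\]
As $\re\Omega$ is exact, Stokes' theorem shows that $G_\infty$ does not vanish identically on $\{|z|=7/8\}$. Both limits are harmonic on the connected set $X\setminus\{|z|\le3/4\}$. By unique continuation there is a bundle map $h$, supported in $U\setminus\mathcal N$, with $\langle\omega_\infty,hG_\infty\rangle\ne0$.

For any anti-self-dual form $\sigma$ the form $\sigma+S^*\sigma$ is closed. Thus a self-dual harmonic form for $(g_R)_{sh}$ is given by
\[
\omega_R+\sigma+S^*\sigma,\qquad\text{where}\quad\sigma=-sh^*(\omega_R+S^*\sigma).
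\]
Its pairing with $\mu$ is $\langle\omega_R,\mu\rangle-s\langle\omega_R,hG_R\rangle+O(s^2)$, uniformly in $R$, because $\|S\|\le1$. A small fixed $s\ne0$ proves the claim.

\subsubsection*{Step 2: the exact local model}
The region $\{|z|\le1/4\}$ is a flat tube of radius $R/4$, in which the coefficients of $\omega_R$ are harmonic. By Fourier expansion in $w$, on $\{|z|\le1/8\}$ we have
\[
\omega_R=\re(c_1\Omega)+d\Bigl(\re\sum_{j\ge2}\frac{c_j}{9j}z^{9j}\,dw+\alpha_R\Bigr),
\]
where $\alpha_R$ and its derivatives are $O(e^{-cR})$ for some $c>0$. Multiply the $1$-form in brackets by a cutoff function of $|z|/r_0$ which vanishes for $|z|\le r_0/2$ and equals $1$ for $|z|\ge r_0$. This defines a closed form $\omega$ on $X$.

If $r_0$ is small and then $R$ is large, the difference $\omega-\re(c_1\Omega)$ is much smaller than $\re(c_1\Omega)$ on $\{r_0/2\le|z|\le r_0\}$. Hence $|\omega^-|<|\omega^+|$ there, and a change of metric in that region makes $\omega$ self-dual. After multiplying $z$ and $\omega$ by constants, we have a pair $(g,\omega)$ such that
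\[
g=|dz|^2+|dw|^2,\qquad\omega=\re\Omega
\]
on a neighbourhood $\{|z|\le r_1\}$ of the torus $Z$. From now on this pair is fixed.

\subsubsection*{Step 3: an expanding sequence}
Stretch the tube again, replacing $|dz|^2$ by $\rho^2|dz|^2$, where $1\le\rho\le R$, $\rho=R$ for $|z|\le r_1/2$, and $\rho=1$ near $|z|=r_1$. The form $\omega$ remains self-dual. Taking $Rz$ as the new coordinate and multiplying $\omega$ by $R^9$, we obtain adapted pairs with a chart of radius $4$, inside a flat tube of radius comparable to $R$.

These metrics are $R$-quasi-isometric to a fixed one. Since $Pm$ is the primitive of $dPm$ of least norm, the norm of $P$ on $L^2$ grows at most polynomially in $R$. For $m$ supported in the unit ball we have
\[
Pm-\beta_0P_0m=-P(d\beta_0\wedge P_0m)^++d\xi,\qquad d^*d\xi=-d^*(\beta_0P_0m).
\]
The data on the right are smooth and supported in a fixed annulus. By interior estimates and \eqref{eq:K}, there is an exponent $A$ such that all derivatives of the kernels $\mathsf s$ and $\mathsf k$ are $O(R^A)$ on the unit ball.

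We claim that the derivatives of $\mathsf k$ of order at most $6$ at $(0,0)$ are $O(e^{-cR})$. By continuity, it is enough to prove such a bound, uniformly, for $K(m,m')$, where $m,m'$ are multipoles at two distinct points near $0$ whose orders $j,j'$ satisfy $j+j'\le6$.

On the complete flat manifold $(\C\times C)/\mathbb Z_9$ solve $d^+a=m$ by means of the Green function of $\C\times C$. The solution has weight at most $j+1$, and differs from its average $\bar a$ over the translations in $w$ by $O(e^{-c|z|})$. The average of $m$ is invariant under the rotation by $2\pi/9$ and has weight at most $7$, so it is invariant under all rotations. It is therefore a combination of the currents
\[
\Delta^i(\delta_Z\,\varpi),\qquad\Delta^i(\partial_z\delta_Z\,dz\wedge dw)
\]
and their conjugates. Since $z^{-1}dz\wedge dw$ is closed, only $\delta_Z\varpi$ contributes to $\bar a$ outside $Z$. Thus $\bar a=c(m)\,d\arg z$ there, for some constant $c(m)$.

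As $Z$ is null-homologous, there is a closed $1$-form $\alpha$ on $X\setminus Z$ which in the tube is the sum of $d\arg z$ and a constant combination $\alpha_0$ of $dw$ and $d\bar w$. Add $c(m)\alpha_0$ to $a$, and cut off the decaying part of $a$ near the boundary of the flat tube. We obtain a current $a_1$ on $X$ which has weight at most $j+1$ in the flat tube, equals $c(m)\alpha$ outside it, and satisfies $d^+a_1=m+O(e^{-cR})$. Define $a_1'$ in the same way. By \eqref{eq:disjoint}, \eqref{eq:gauge} and the polynomial bound on $P$,
\[
K(m,m')=\int_X\omega\wedge a_1\wedge a_1'+O(e^{-c'R}).
\]
The integrand vanishes outside the flat tube because $\alpha\wedge\alpha=0$, and the integral over the tube vanishes for weight reasons. This proves the claim.

Now rescale by $\delta=R^{-A-1}$. By \eqref{eq:scaling} we get an expanding sequence. Apply Theorem \ref{thm:control} with $W=W(\{0\},J)$, with $\varepsilon_\nu$ tending to $0$ slowly enough, and with $\kappa=0$. After shrinking the chart and undoing the rescaling, we obtain the required pair. \qed

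\section{Concentrated instantons}\label{sec:gluing}

In this section we glue small instantons to the trivial connection and compute the obstruction to second order.

Fix a basis $\tau_a$ of $\mathfrak{su}(2)\simeq\R^3$ in which the bracket is the cross product, so that $F^3_A=dA^3+A^1\wedge A^2$. A \emph{frame} is a triple $m=(m^1,m^2,m^3)$ of orthogonal constant self-dual forms of the same length $|m|>0$. We fix the orientation of frames and a constant $c>0$ so that
\[
I_m=\frac{|x|^2}{|x|^2+c|m|}\sum_aP_0(m^a\delta_0)\,\tau_a
\]
is the standard instanton of charge one on $\R^4$, in the singular gauge. A \emph{configuration} $u=(x_i,m_i)_{i=1}^k$ consists of distinct points of a chart and of frames. We set
\[
M^a(u):=\sum_im_i^a\,\delta_{x_i}.
\]

\subsection{The obstruction map}
Fix a configuration $u^0$ whose frames are all equal to an orthonormal frame $e$. Let $(g_p,\omega_p)$ be a smooth family of metrics and self-dual harmonic forms, with $p$ near $0$ in a finite-dimensional vector space. We assume that all the $g_p$ are Euclidean on fixed disjoint balls around the points $x_i^0$. We also assume that $(g_p,\omega_p)$ is independent of $p$ on the support of a self-dual form $\psi$, which is disjoint from these balls and satisfies $\langle\omega_p,\psi\rangle=1$.

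Choose smaller concentric balls $B_i$. For $u$ near $u^0$ choose diffeomorphisms $\varphi_u$ of $X$, depending smoothly on $u$ and supported in the larger balls, with $\varphi_{u^0}=\mathrm{id}$, which on each $B_i$ are similarities carrying $e^a\delta_{x_i^0}$ to $m_i^a\delta_{x_i}$. Let $\beta_i^0$ be translates of one radial cutoff function, supported in $B_i$ and equal to $1$ near $x_i^0$, and put $\beta_i=\beta_i^0\circ\varphi_u^{-1}$. Define
\begin{align*}
\alpha^a&:=P\bigl(M^a-\langle\omega_p,M^a\rangle\psi\bigr),\\
Q^3(u,p)&:=\int_X\omega_p\wedge\Bigl(\alpha^1\wedge\alpha^2-\sum_i\beta_i^2\,P_0(m_i^1\delta_{x_i})\wedge P_0(m_i^2\delta_{x_i})\Bigr),
\end{align*}
and define $Q^1,Q^2$ by cyclic permutation. Pulling back by $\varphi_u$, one sees that $Q$ is smooth in $(u,p)$.

\begin{proposition}\label{prop:gluing}
For $(u,p)$ in a fixed neighbourhood of $(u^0,0)$ and all small $t>0$ there are connections $A$ with $c_2=k$, depending smoothly on $(u,p)$, such that
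\[
F_A^+=\psi\otimes f,\qquad f=f(u,p,t)\in\mathfrak{su}(2),
\]
for the metric $g_p$ and a fixed trivialization over the support of $\psi$. They have the following properties, where all estimates also hold for the derivatives in $(u,p)$.
\begin{itemize}
\item[(i)] The image of $d_A^+$ and the space $\psi\otimes\mathfrak{su}(2)$ span all self-dual forms with values in the adjoint bundle.
\item[(ii)] As $t\to0$, $\varphi_u^*(t^{-1}F_A^a-d\alpha^a)\to0$ in $L^2$ on compact subsets of $X\setminus\{x_1^0,\dots,x_k^0\}$.
\item[(iii)] There is a function $\gamma(t)$, with $\gamma(t)/t$ tending to a nonzero limit, such that
\[
f^a=\gamma(t)\,\langle\omega_p,M^a(u)\rangle+t^2Q^a(u,p)+O(t^{5/2}|\log t|).
\]
\end{itemize}
\end{proposition}

\begin{proof}
We pull everything back by $\varphi_u$. The configuration becomes $u^0$, and the conformal structure is described by a small bundle map $h=h(u,p)$ which vanishes on the balls $B_i$ and on the support of $\psi$. We must solve $F_A^++hF_A^-=\psi\otimes f$. Let $r$ be the distance to the nearest point $x_i^0$, and put
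\[
I:=\sum_i\beta_i^0\,I_{te}(x-x_i^0).
\]
This is a smooth connection on a bundle with $c_2=k$, written in a trivialization away from the points $x_i^0$. It does not depend on $(u,p)$, and $|I|\le Ct/(r(r^2+t))$.

\emph{Step 1: an approximate right inverse.} We follow \cite{DK}, Sect.~7.2. Put $\|b\|=\|b\|_{L^4}+\|d_Ib\|_{L^2}$. The standard instanton on $S^4$ is regular. By conformal invariance, the operator $d^+$ coupled to the $i$-th instanton has a right inverse $P_i$ which is bounded from $L^2$ to the corresponding norm, uniformly in $t$.

Using a partition of unity, split a self-dual form as $\xi=\xi_0+\sum\xi_i$, with $\xi_0$ supported in $\{r\ge t^{1/4}\}$ and $\xi_i$ in $\{|x-x_i^0|\le2t^{1/4}\}$. Choose logarithmic cutoff functions $\chi_0,\chi_i$ which equal $1$ on these sets, are supported in $\{r\ge t^{3/8}\}$ and $\{|x-x_i^0|\le t^{1/8}\}$ respectively, and whose differentials tend to $0$ in $L^4$. Set
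\[
b(\xi)=\chi_0P\bigl(\xi_0-\langle\omega_0,\xi_0\rangle\psi\bigr)+\sum_i\chi_iP_i\xi_i,\qquad f(\xi)=-\langle\omega_0,\xi_0\rangle,
\]
where $P$ and $\omega_0$ refer to $p=0$. The $L^4$ norm of $I$ on the support of $\chi_0$ is $O(t^{1/4})$. H\"older's inequality gives
\[
\|b(\xi)\|+|f(\xi)|\le C\|\xi\|_{L^2},\qquad\|d_I^+b(\xi)-\psi\otimes f(\xi)-\xi\|_{L^2}=o(1)\|\xi\|_{L^2}.
\]

\emph{Step 2: the solution.} Write $\alpha^a=\sum_i\beta_i^0P_0(e^a\delta_{x_i^0})+b_1^a$. The form $b_1$ is smooth, and $d^+b_1=0$ near the points $x_i^0$. Let $\eta$ be a cutoff function of $r/\sqrt t$ which vanishes for $r\le\sqrt t$ and equals $1$ for $r\ge2\sqrt t$. Put $A_1=I+t\eta b_1$. Then
\[
\bigl\|F_{A_1}^++hF_{A_1}^-+t\,\psi\otimes\langle\omega_p,M\rangle\bigr\|_{L^2}=O(t^{3/2}).
\]
Indeed, away from the points $x_i^0$ we have $A_1=t\alpha+O(t^2)$. Near them the error consists of $t\,d\eta\wedge b_1$, of $t[I\wedge\eta b_1]$ and of a term $O(t^2)$, while $d\eta$ and $I$ are $O(\sqrt t)$ in $L^2$.

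We look for $A=A_1+b(\xi)$ and $f=-t\langle\omega_p,M\rangle+f(\xi)$. This gives a quadratic equation for $\xi\in L^2$ whose coefficients are uniformly bounded, together with their derivatives in $(u,p)$. If $h$ and $t$ are small, its linear part is within $1/2$ of the identity. The contraction principle yields a solution $\xi=O(t^{3/2})$, with the same bound for its derivatives.

For fixed $t$ the operator $\xi\mapsto b(\xi)$ is pseudodifferential of order $-1$, and the equation is elliptic. Writing $b(\xi)$ as the sum of a smooth form and a form small in $L^4$, one finds that $\xi\in L^q$ for some $q>2$. The usual bootstrap then shows that $\xi$ is smooth, jointly with the parameters. Property (i) holds because the linearized equation is invertible, and (ii) follows from the bound on $\xi$.

\emph{Step 3: the expansion.} For fixed $t$ we have $A=O(1/r)$, so that $\int\omega_p\wedge dA^3=0$. Hence
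\[
f^3=\int_X\omega_p\wedge F_A^3=\int_X\omega_p\wedge A^1\wedge A^2 .
\]
Since $\|A_1\|_{L^{4/3}}=O(t|\log t|)$, the terms containing $b(\xi)$ are $O(t^{5/2}|\log t|)$.

The self-dual part of $P_0(e^1\delta_0)\wedge P_0(e^2\delta_0)$ is a nonzero constant multiple of $r^{-6}e^3$, and the coefficients of $\omega_p$ are harmonic on $B_i$. By the mean value property, $I^1\wedge I^2$ contributes exactly $\gamma(t)\langle\omega_p,M^3\rangle$, where $\gamma(t)$ is a nonzero constant multiple of
\[
t^2\int_0^\infty\frac{\beta_i^0(r)^2\,r\,dr}{(r^2+ct)^2}\sim\frac t{2c}.
\]
Finally, $t^{-1}\eta I^a-\sum_i\beta_i^0P_0(e^a\delta_{x_i^0})$ is $O(\sqrt t)$ in $L^1$. So the remaining terms add up to $t^2Q^3+O(t^{5/2})$. The other components are treated in the same way.
\end{proof}

\subsection{The gluing map is an embedding}
Constant gauge transformations rotate all the frames at once. We remove them by restricting to the \emph{slice} of configurations for which $m_1$ is a positive multiple of $e$. It has dimension $8k-3$.

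\begin{lemma}\label{lem:embedding}
Assume that the $1$-jet of $\omega_0$ vanishes at the points $x_i^0$. There is a neighbourhood of $u^0$ in the slice on which, for all small $p$ and $t$, the map $u\mapsto[A]$ is an embedding into $\mathrm B_k(X)$.
\end{lemma}

\begin{proof}
Put $F^a=d\alpha^a$. Near $x_i$ this triple is, up to a bounded term, an orthogonal basis of $\Lambda^-$ whose elements have length $C|m_i|\,|x-x_i|^{-4}$. The curvature of a reducible connection has rank at most one, so $A$ is irreducible by Proposition \ref{prop:gluing}(ii).

The pairings of $t^{-2}\sum F_A^a\otimes F_A^a$ with test tensors supported away from the points $x_i^0$ are smooth functions on $\mathrm B_k(X)$. As $p,t\to0$ they converge, in $C^1$ with respect to $u$, to the corresponding pairings of $\Gamma(u)=\sum F^a\otimes F^a$, taken at $p=0$. It is therefore enough to prove that $\Gamma$ is an immersion at $u^0$.

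Suppose that $\dot\Gamma=0$ for a tangent vector $\dot u$ to the slice. The leading singularities of the trace of $\dot\Gamma$ show that the points $x_i$ and the lengths $|m_i|$ are stationary. In particular $\dot F$ is smooth at $x_1$. Near $x_1$ the condition $\dot\Gamma=0$ means that $\dot F^a=\sum\xi_{ab}F^b$ for a skew matrix of functions $\xi$. Since $F$ and $\dot F$ are closed,
\[
\sum_bd\xi_{ab}\wedge F^b=0 .
\]
For an orthonormal basis $F^b$ of $\Lambda^-$ these equations force $d\xi=0$. Indeed, if $J_a$ are the corresponding complex structures, they say that the three forms $J_1d\xi_{23}$, $J_2d\xi_{31}$, $J_3d\xi_{12}$ are pairwise opposite. The same conclusion holds for nearby bases, so $\xi$ is constant near $x_1$. As $\dot F$ is bounded there, $\xi=0$.

By the assumption on $\omega_0$, the forms $\dot F^a$ are closed and anti-self-dual outside the points $x_i$. Unique continuation gives $\dot F=0$. Looking at the poles, we get $\dot m_i=0$ for all $i$.
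\end{proof}

\section{Components of prescribed type}\label{sec:components}

\subsection{A finite-dimensional model}
Let $N\subset\R^n$ be a domain. Choose a closed ball $D\subset\R^n$ and a polynomial $q$, positive on $\partial D$, such that $0$ is a regular value of $q|_D$ and $D\cap\{q\le0\}$ is diffeomorphic to $N$. Every polynomial is a combination of powers of linear forms. So there is an integer $k_0(N)$ such that for all $k\ge k_0(N)$ we can write
\[
q(y)=\sum_{i=1}^kq_i(\ell_i(y)),
\]
where the $q_i$ are polynomials in one variable, the linear forms $\ell_i$ span the dual of $\R^n$, and $\ell_1=0$. When $N$ is a point we take $q=-1$ and $k_0=1$.

Fix $k\ge k_0(N)$ and a configuration $u^0$ as in Section \ref{sec:gluing}, whose points form a subset $T$ of $Z\setminus\{0\}$. A nearby point of the slice is described by the displacements $v_i=x_i-x_i^0$, the lengths $t_i=|m_i|=1+a_i$, and exponential coordinates $\vartheta_2,\dots,\vartheta_k\in\R^3$ for the directions of the frames. Let $\partial$ be a unit vector tangent to $Z$, and embed $\R^n$ in the space of displacements by
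\[
y\longmapsto\bigl(\ell_1(y)\partial,\dots,\ell_k(y)\partial\bigr).
\]
Complete $y$ to linear coordinates $(y,\phi)$ on $(\R^4)^k$, so that this subspace is $\{\phi=0\}$, and put $\xi=(\phi,a,\vartheta)$. Then $(y,\xi)$ are coordinates on the slice. The vector $v_1$ and the components of the $v_i$ transversal to $Z$ are linear in $\phi$.

A \emph{test form} is a $k$-tuple $\lambda=(\lambda_i)$ of closed self-dual forms with polynomial coefficients, where $\lambda_i$ is written in coordinates centred at $x_i^0$. It defines a linear form on the multipoles supported in $T$, which vanishes on the null ones. We write
\[
\lambda(u):=\bigl(\langle\lambda,M^a(u)\rangle\bigr)_{a=1,2,3}\in\R^3 .
\]
A finite sum $\kappa=\sum\lambda\wedge\lambda'$ defines an element of $W(T,J)^*$ for every $J$, and a function $\kappa(u)=\sum\lambda(u)\times\lambda'(u)$. The third component of this function is $\kappa(M^1,M^2)$.

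Let $d\ge2$ be an integer bounding the degrees of the $q_i$. For $\rho>0$ put $\sigma=\rho^{1/d}$, and for a map $F$ from the slice to $\R^3$ define its \emph{rescaling}
\[
F_{[\rho]}(y,\xi):=\bigl(\rho^{-1}F^1,\ \rho^{-1}F^2,\ \rho^{-2}F^3\bigr)(\sigma y,\rho\xi).
\]

\begin{proposition}\label{prop:model}
There are a test form $\lambda$ and sums $\kappa_\rho$ as above, built from forms of degree at most $d$ and converging to some $\kappa_0$ as $\rho\to0$, with the following property. The maps $(\kappa_\rho-\lambda)_{[\rho]}$ converge in $C^1$ on compact sets. On $\{y\in D\}$ the limit has $0$ as a regular value, and its zero set is diffeomorphic to $\Sigma_k(N)$ and does not meet $\{y\in\partial D\}$.
\end{proposition}

\begin{proof}
We construct $\kappa_\rho$ as a sum of three terms. Note that for linear functions $l,l'$ on $\R^4$ there is a unique linear function $l''$ such that $le^1+l'e^2+l''e^3$ is closed. We denote this form by $[l,l']$.

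\emph{The frames.} Let $\epsilon_i^a$ be the test form which equals $e^a$ at the $i$-th point and $0$ at the others. Then $\epsilon_i^a(u)=t_in_i^a$, where $(n_i^a)_a$ is an oriented orthonormal basis of $\R^3$, and $n_1^a=n^a$ is the standard basis. Let $\lambda_1$ be the test form $[l,0]$ at the first point, for some $l\neq0$. For a constant $C$ put
\begin{align*}
\kappa'&=C\,\epsilon_1^2\wedge\epsilon_1^3+\epsilon_1^3\wedge\lambda_1+\sum_{i\ge2}\bigl(2\,\epsilon_i^1\wedge\epsilon_i^2-\epsilon_1^1\wedge\epsilon_i^2+\epsilon_1^2\wedge\epsilon_i^1\bigr),\\
\lambda&=C\,\epsilon_1^1+2\sum_{i\ge2}(\epsilon_i^3-\epsilon_1^3).
\end{align*}
Then $\kappa'(u)-\lambda(u)$ equals
\[
Ct_1a_1n^1+t_1^2\,l(v_1)\,n^2+\sum_{i\ge2}\Bigl(2t_ia_in_i^3-t_1t_i\,(n^1\times n_i^2-n^2\times n_i^1)+2t_1n^3\Bigr).
\]
This is a function of $\xi$ alone, and vanishes at $\xi=0$. The linear parts of its first two components are
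\[
L_1=Ca_1+(\text{linear in }\vartheta),\qquad L_2=l(v_1)+(\text{linear in }\vartheta),
\]
where the terms in $\vartheta$ do not depend on $C$. Since $n_i^a\cdot n^a=1-\frac12(|\vartheta_i|^2-\vartheta_{i,a}^2)+O(|\vartheta_i|^3)$, the third component is
\[
H_0+O(|\xi|^3),\qquad H_0:=\sum_{i\ge2}\Bigl(2a_i^2-2a_1a_i+\tfrac12|\vartheta_i|^2+\tfrac12\vartheta_{i,3}^2\Bigr).
\]
We fix $C>0$ so large that $H:=H_0+|\phi|^2$ is positive definite on the kernel of $L_1$ in the space of the variables $\xi$.

\emph{The linear relations between the positions.} Write a coordinate $\phi_j$ as $\sum_il_i(v_i)$, and consider the test forms $\mu_j=([l_i,0])_i$ and $\mu_j'=([0,l_i])_i$. In the region $y=O(\sigma)$, $\xi=O(\rho)$ we have
\[
\mu_j(u)=(\phi_j,0,O(\sigma))+O(\sigma\rho),\qquad\mu'_j(u)=(0,\phi_j,O(\sigma))+O(\sigma\rho).
\]
Hence the rescaling of $\kappa'':=\sum_j\mu_j\wedge\mu_j'$ converges to $(0,0,|\phi|^2)$.

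\emph{The polynomial.} Choose an orthogonal complex structure on $\R^4$ for which $e^2$ is the real part of a constant $(2,0)$-form $\Theta$, and a complex linear function $\zeta$ with $\zeta(\partial)=1$. The forms $\re(q_i(\zeta/\sigma)\Theta)$ define a test form $\Psi_\sigma$. Since $\rho/\sigma\to0$, we have $\Psi_\sigma(\sigma y,\rho\xi)\to q(y)\,n^2$. Hence the rescaling of
\[
\kappa_\rho''':=\rho^2\,\epsilon_1^1\wedge\Psi_\sigma
\]
converges to $(0,0,q(y))$. On the other hand, the coefficients of $\kappa'''_\rho$ are $O(\rho)$.

Put $\kappa_\rho=\kappa'+\kappa''+\kappa'''_\rho$. All the estimates above can be differentiated in the rescaled variables, and the limit is
\[
\bigl(L_1(\xi),\ L_2(\xi),\ H(\xi)+q(y)\bigr).
\]
The forms $L_1,L_2$ are independent, and $H$ is positive definite on their common kernel, which has dimension $8k-5-n$. Over $D$ the zero set is therefore regular and diffeomorphic to
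\[
\{(y,\xi')\in D\times\R^{8k-5-n}\mid q(y)+|\xi'|^2=0\}\simeq\Sigma_k(N).\qedhere
\]
\end{proof}

\subsection{Adding one component}

\begin{theorem}\label{thm:step}
Let $r\geq 1$, let $(g,\omega)$ be an adapted pair of level $2r+8$, and let $\mathcal O$ be a $C^r$-open set of metrics containing $g$. Fix a domain $N$, a charge $k\ge k_0(N)$ and an integer $J'$. For all small $t>0$ there is an adapted pair $(g^t,\omega^t)$ of level $J'$, with a smaller chart, such that:
\begin{itemize}
\item[(i)] $g^t=g$ outside the original chart, and as $t\to0$ the metrics $g^t$ converge in $C^\infty$ to a metric in $\mathcal O$;
\item[(ii)] $\M_k(X,g^t)$ has a regular component which is diffeomorphic to $\Sigma_k(N)$ and null-homotopic in $\mathrm B_k(X)$, and on which the curvature concentrates at $k$ points as $t\to0$.
\end{itemize}
\end{theorem}

\begin{proof}
\emph{Step 1: the metrics.} Take $T$, $\lambda$ and $\kappa_\rho$ from Proposition \ref{prop:model}, fix $J>2d$, and put
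\[
W=W(T,J)\oplus W(\{0\},J').
\]
Rescale the pair by $\delta\to0$. By Lemma \ref{lem:scaling} the interaction forms are $O(\delta^{2r+3})$ on $W$, so Theorem \ref{thm:control} applies with $\varepsilon=\delta^{r+1}$. In the original coordinates the resulting changes of metric have $C^r$ norm $O(\varepsilon\delta^{-r})=O(\delta)$. We fix $\delta$ so small that the new metrics lie in $\mathcal O$, and from now on work with the rescaled pair. We have a family of metrics, parameterized by $(\kappa,\kappa^\circ)$ near $0$ in $W(T,J)^*\oplus W(\{0\},J')^*$, whose interaction forms on $W$ are $(\kappa,\kappa^\circ)$. Multiplying $\lambda$ and $\kappa_\rho$ by the same small positive constant, we may assume that $(\kappa_0,0)$ is an interior point of this family.

The components of $\lambda$ are constant forms. Apply Lemma \ref{lem:theta} in small disjoint balls around the points of $T$, which avoid $0$ and the supports of the previous changes. We get a closed form $\theta$ which agrees with $\lambda$ up to order $J$ at these points, and a further deformation of the metrics, with parameter $s$, for which $\omega+s\theta$ is self-dual. Near $0$ nothing has changed. By the implicit function theorem there is a smooth function $\kappa^\circ(\kappa,s)$, defined near $(\kappa_0,0)$ and vanishing for $s=0$, for which the pair has level $J'$.

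We apply Proposition \ref{prop:gluing} to this family, with $p=(\kappa-\kappa_0,s)$, and we choose
\[
t=\rho^5,\qquad\kappa=\kappa_\rho,\qquad s=-t^2/\gamma(t).
\]
This defines $(g^t,\omega^t)$, and (i) holds.

\emph{Step 2: the obstruction.} We have
\begin{equation}\label{eq:obstruction}
t^{-2}f=t^{-2}\gamma(t)\langle\omega,M\rangle-\langle\theta,M\rangle+Q(u,p)+O(t^{1/2}|\log t|).
\end{equation}
We claim that
\begin{equation}\label{eq:claim}
t^{-2}f=\kappa_\rho(u)-\lambda(u)+o(\rho^2)
\end{equation}
at $u=(\sigma y,\rho\xi)$, in $C^1$ on compact sets of the variables $(y,\xi)$.

In this region the points $x_i$ lie at distance $O(\sigma)$ from $T$ and at distance $O(\rho)$ from $Z$. So the first term of \eqref{eq:obstruction} is $O(\rho^8/t)=O(\rho^3)$, the second is $-\lambda(u)+O(\sigma^J)$, and the last is $O(\rho^{5/2}|\log\rho|)$. Note that $\sigma^J=o(\rho^2)$.

It remains to compute $Q$. Setting $s=0$ changes it by $O(t)$, and omitting the terms $\langle\omega,M^a\rangle\psi$ changes it by $O(\rho^8)$. After these changes $Q^3-K_\beta(M^1,M^2)$ is the real part of
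\[
\int\Omega\wedge\Bigl(\beta\,P_0M^1\wedge P_0M^2-\sum_i\beta_i^2\,P_0(m_i^1\delta_{x_i})\wedge P_0(m_i^2\delta_{x_i})\Bigr).
\]
This expression is smooth in the points $x_i$ and in the radii of the functions $\beta_i$, and for fixed radii it is bilinear in the forms $m_i^1,m_j^2$. It has weight $9$ under a simultaneous rotation of the points and of the forms, while the forms account for a weight of at most $2$. Hence it vanishes to order $7$ in the transversal coordinates of the points, and is $O(\rho^7)$.

Finally, expand the kernel of $K_\beta$ at the points of $T\times T$ up to order $J$. The coefficients of transversal degree at most $6$ are values of $K$ on $W(T,J)$, so they agree with those of $\kappa_\rho$. The other terms, for both $K_\beta$ and $\kappa_\rho$, are $O(\rho^7)+O(\sigma^J)$. The same applies to $Q^1$ and $Q^2$, and \eqref{eq:claim} is proved.

\emph{Step 3: the component.} By \eqref{eq:claim} and Proposition \ref{prop:model}, for small $t$ the zero set of $f$ in the slice contains a closed submanifold $\Sigma\simeq\Sigma_k(N)$, along which $df$ is surjective. It shrinks to $u^0$ as $t\to0$. The corresponding connections are anti-self-dual. By Lemma \ref{lem:embedding} they form a submanifold of $\mathrm B_k(X)$, which is contained in the image of a ball.

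Differentiating $F_A^+=\psi\otimes f$ with respect to $u$, we see that the image of $d_A^+$ contains $\psi\otimes\mathfrak{su}(2)$ at the points of $\Sigma$. By Proposition \ref{prop:gluing}(i) the operator $d_A^+$ is surjective there. Hence near $\Sigma$ the moduli space is a manifold of dimension $8k-6=\dim\Sigma$. So $\Sigma$ is open in $\M_k(X,g^t)$. Being compact and connected, it is a component. The curvature concentrates by Proposition \ref{prop:gluing}(ii).
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
There are countably many domains up to diffeomorphism. Choose a sequence $(N_j,k_j)_{j\ge1}$ in which every pair $(N,k)$ with $k\ge k_0(N)$ occurs infinitely often. Let $\mathcal U_j$ be the set of smooth metrics which admit $j$ distinct regular null-homotopic components, of charges $k_1,\dots,k_j$ and diffeomorphic to $\Sigma_{k_1}(N_1),\dots,\Sigma_{k_j}(N_j)$. By the implicit function theorem, a compact regular component moves by a small isotopy under a $C^3$-small change of the metric. So $\mathcal U_j$ is open in the $C^3$ topology.

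We construct adapted pairs $(g^{(j)},\omega^{(j)})$ of level $2(j+3)+8$, with $g^{(j)}\in\mathcal U_j$, whose charts lie in $U$ and whose metrics equal $g_0$ outside $U$. For $j=0$ we use Theorem \ref{thm:existence}. Given the pair of index $j-1$, we apply Theorem \ref{thm:step} to $(N_j,k_j)$, with $r=j+2$, with $J'=2(j+3)+8$, and with a neighbourhood $\mathcal O\subset\mathcal U_{j-1}$ of $g^{(j-1)}$. As $t\to0$ the metrics $g^t$ converge to a point of $\mathcal U_{j-1}$. Hence they admit $j-1$ components of the required types on which the curvature stays bounded. The new component is different from these, because its curvature concentrates. So $g^t\in\mathcal U_j\cap\mathcal O$ for small $t$, and we take such a metric as $g^{(j)}$.

At each stage choose a closed $C^3$-ball centred at $g^{(j)}$ and contained in $\mathcal U_j$. We take $\mathcal O$ so small that it lies in the interiors of all the previous balls, and that
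\[
\|g^{(j)}-g^{(j-1)}\|_{C^{j+2}}<2^{-j}.
\]
The metrics $g^{(j)}$ then converge in $C^\infty$ to a metric $g$ which belongs to every $\mathcal U_j$ and equals $g_0$ outside $U$. \qed

\appendix

\section{A local deformation of the harmonic form}

Where a self-dual form does not vanish, any small closed perturbation of it is self-dual for a nearby metric. Along $Z$ this fails, and the perturbation must be chosen with some care.

\begin{lemma}\label{lem:theta}
Let $B_1\subset\C^2$ be a ball centred at a point $x_1\in Z$, $\lambda$ a constant self-dual form, and $J$ an integer. There are a closed form $\theta$ with compact support in $B_1$, and a smooth family of metrics defined for $s$ near $0$, such that:
\begin{itemize}
\item $\theta=\lambda+O(|x-x_1|^{J+1})$;
\item the metrics are Euclidean for $s=0$, and for all $s$ they are Euclidean on a fixed neighbourhood of $x_1$ and outside a fixed compact subset of $B_1$;
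\item $\re\Omega+s\theta$ is self-dual for the metric with parameter $s$.
\end{itemize}
\end{lemma}

\begin{proof}
After a translation and a dilation we may assume that $x_1=0$ and that $B_1$ has radius $2$. Let $\chi$ be a function supported in $[-1/4,1/4]$ and equal to $1$ on $[-1/8,1/8]$. For a complex polynomial $q$ and $\zeta=a+ib$ put
\[
u_q(\zeta)=\chi\Bigl(\frac b{1-a^2}\Bigr)\re\bigl(q(\zeta)\,e^{-1/(1-\zeta^2)}\bigr)\quad\text{for }|a|<1,
\]
and $u_q=0$ elsewhere. On the support of the cutoff we have $\re(1-\zeta^2)^{-1}\ge\frac14(1-a^2)^{-1}$. So $u_q$ is smooth, and all its derivatives are $O((1-a^2)^l)$ for every $l$. It is harmonic where $|b|<(1-a^2)/8$.

Write $z=b_1+ib_2$, $w=a_1+ia_2$ and $\zeta_j=a_j+ib_j$. For polynomials $q_1,q_2$ and a constant anti-self-dual form $e$, put
\[
u=u_{q_1}(\zeta_1)\,u_{q_2}(\zeta_2),\qquad\theta=dd^*(ue).
\]
The form $\theta^-$ is a constant multiple of $(\Delta u)e$. It is supported in the closed set
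\[
\mathcal E=\{|a_1|,|a_2|\le1\ \text{ and }\ |b_j|\ge(1-a_j^2)/8\ \text{ for some }j\},
\]
which does not contain $0$. On $\mathcal E$ all the derivatives of $\theta$ are $O(|z|^l)$ for every $l$.

By a suitable choice of $q_1$ and $q_2$, we can make $u$ agree to any given order at $0$ with any product $\re(c_1\zeta_1^i)\re(c_2\zeta_2^j)$ with $i+j=2$. These products span an $8$-dimensional subspace of the $9$-dimensional space of harmonic quadratic forms. The map $u\mapsto(e\mapsto dd^*(ue))$ identifies the latter space with $\operatorname{Hom}(\Lambda^-,\Lambda^+)$. The maps with values in a given proper subspace of $\Lambda^+$ form a space of dimension at most $6$. Hence a finite sum $\theta$ of forms of the above type has the required jet at $0$.

Put $\omega_s=\re\Omega+s\theta$. For small $s$ we have $|\omega_s^+|\ge c|z|^8$ on $\mathcal E$. Define
\[
h_s(F)=-s\,(\theta^-\cdot F)\,\frac{\omega_s^+}{|\omega_s^+|^2}
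\]
on $\mathcal E\setminus Z$, and $h_s=0$ elsewhere. Since $\theta^-$ vanishes to infinite order along $Z$, this is smooth in $(s,x)$. It satisfies $\omega_s^-=-h_s^*\omega_s^+$, so the metrics defined by $h_s$ have the required properties.
\end{proof}

\end{document}
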